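\documentclass[a4paper,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\def\N{\mathbb N}\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\B{\mathbb B}
\def\D{\mathcal D}\def\E{\mathcal E}\def\M{\mathcal M}\def\LL{\mathcal L}
\def\eps{\varepsilon}
\DeclareMathOperator{\WF}{WF}\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\real}{Re}\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Holmgren's Theorem in Higher Codimension: the Sharp Regularity of the Submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

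\begin{abstract}
If a solution of a linear equation with analytic coefficients vanishes to infinite order on a non-characteristic submanifold, then it vanishes nearby, provided the submanifold is a smooth hypersurface or is quasianalytic. We determine the regularity needed in higher codimension. Uniqueness holds, also for quasianalytic coefficients, as soon as the derivatives of order $k$ of the submanifold are bounded by $\exp(Ce^k)$. This covers every Gevrey submanifold. The base $e$ cannot be increased. In particular the theorem is false for smooth submanifolds: the wave equation has a smooth solution of full support that vanishes to infinite order along a smooth timelike curve. The same threshold governs Boman's microlocal vanishing theorem.
\end{abstract}
\keywords{Holmgren's theorem, Boman's theorem, ultradifferentiable wavefront set, Denjoy-Carleman classes, wave equation}
\subjclass[2020]{35A02; 35A18; 35B60; 26E10; 35L05}
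\maketitle

\section{Introduction}
The purpose of this paper is to find out how regular a submanifold has to be for Holmgren's uniqueness theorem to hold on it. In codimension greater than one the results of Baouendi-Zachmanoglou \cite{BZ}, Boman \cite{Bo92,Bo95} and F\"urd\"os \cite{Fu} require it to be analytic or quasianalytic. We show that this requirement is far from necessary, that smoothness alone is not sufficient, and we locate the transition exactly.

Let $P$ be a linear differential operator with analytic coefficients and let $S$ be a submanifold whose conormal bundle $N^*S$ does not meet $\Char P$. Suppose that $Pu=0$ and that $u$ is \emph{flat} on $S$, that is, all derivatives of $u$ vanish there. If $S$ is a smooth hypersurface, one can replace $u$ by zero on one side and obtain another solution. The theorem of Holmgren \cite{Hol}, see also John \cite{Jo}, then gives $u=0$ near $S$. Its microlocal explanation goes back to H\"ormander \cite{Ho71} and Sato-Kawai-Kashiwara \cite{SKK}.

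In higher codimension there are no sides. Baouendi and Zachmanoglou \cite{BZ} proved that the conclusion persists if $S$ is real-analytic. Boman \cite{Bo92,Bo95} found that the equation plays no role here: it suffices that $N^*S$ avoids the analytic wavefront set of $u$, or its wavefront set $\WF_\M u$ with respect to a quasianalytic Denjoy-Carleman class, cf.\ also H\"ormander \cite{Ho93}. Related theorems were proved by Baouendi-Treves \cite{BT} for CR and hypo-analytic structures, and by Lebeau \cite{Le} for wave equations with time-independent coefficients and lines parallel to the time axis.

F\"urd\"os \cite{Fu} showed that $\WF_\M u$ is invariant under diffeomorphisms of class $\{\M\}$ and deduced Boman's theorem for quasianalytic submanifolds. He also proved the microlocal elliptic regularity theorem and Holmgren's theorem for quasianalytic coefficients, which were extended to other classes by F\"urd\"os-Nenning-Rainer-Schindl \cite{FNRS}. The argument for submanifolds rests on straightening $S$ within a quasianalytic class. We know of no result, positive or negative, for general operators and less regular $S$.

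Suppose that $S$ is locally the graph of a map $\gamma$ with
\begin{equation}\label{intro}
|\partial^\alpha\gamma|\le\exp\bigl(Cb^{|\alpha|}\bigr),\qquad\alpha\in\N_0^m .
\end{equation}
Our main result, Corollary \ref{main}, states that \emph{the theorems of Holmgren and Boman hold on all such submanifolds if and only if $b\le e$}. The positive part allows quasianalytic coefficients of moderate growth. It applies to all Gevrey submanifolds, and more generally to submanifolds of any regular Denjoy-Carleman class, quasianalytic or not.

The negative part holds already for $\partial_t^2-\partial_x^2-\partial_y^2$. For every $b>e$ we construct a timelike curve satisfying \eqref{intro} and a smooth wave, with support $\R^3$, that is flat along it. Thus an observer who moves on a smooth worldline and records all derivatives of a wave may record nothing at all. In contrast to non-uniqueness theorems such as that of Alinhac-Baouendi \cite{AB}, no non-analytic coefficient is involved. The same happens locally for analytic strictly hyperbolic operators. We also show that on an arbitrary smooth $S$ uniqueness is restored if $|u|\le C\exp(-|\log\dist(\cdot,S)|^{1+\delta})$ for some $\delta>0$.

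Section \ref{sec:classes} collects the classes and the facts about wavefront sets that we use. In section \ref{sec:graphs} we do not straighten $S$ but deform it through analytic graphs with a common boundary. The lens-shaped deformation is borrowed from the classical proofs of Holmgren and John. The derivatives of $u$ along these graphs satisfy a system of integral inequalities. In section \ref{sec:DC} we prove a theorem of Denjoy-Carleman type for this system, and this is where the number $e$ appears. The counterexample is built in section \ref{sec:flat}: each small, rapid oscillation added to a curve allows the order of vanishing to be raised by one. The main theorems are stated and proved in section \ref{sec:uniq}.

\section{Ultradifferentiable classes and submanifolds}\label{sec:classes}
We write points of $\R^N=\R^m\times\R^d$ as $(t,x)$ and covectors as $(\tau,\xi)$. The letters $C,c$ denote positive constants that may change from line to line.

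Given a positive sequence $\M=(M_k)_k$, the Denjoy-Carleman class $\E_\M$ consists of the smooth functions that satisfy $|\partial^\alpha f|\le C^{|\alpha|+1}M_{|\alpha|}$ on each compact set. As in \cite{Fu} we call $\M$ \emph{regular} if $M_0=M_1=1$, the sequence $M_k/k!$ is logarithmically convex, $M_{k+1}\le C^{k+1}M_k$ and $(M_k/k!)^{1/k}\to\infty$. It has \emph{moderate growth} if $M_{j+k}\le C^{j+k}M_jM_k$, and it is \emph{quasianalytic} if $\sum M_{k-1}/M_k=\infty$.

\emph{From now on $\M$ is either the sequence $(k!)_k$ or a regular quasianalytic sequence of moderate growth.} In the first case $\E_\M$ is the real-analytic class. In both cases $\M$ is logarithmically convex and
\begin{equation}\label{M}
k!\le M_k\le e^{Ck^2},\qquad M_{2k}\le C^kM_k^2,\qquad \sum_k\frac{M_{k-1}}{M_k}=\infty .
\end{equation}
We denote by $\WF_\M u$ the wavefront set with respect to $\E_\M$ of H\"ormander \cite[section 8.4]{Ho}. It contains the smooth wavefront set $\WF u$.

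\begin{Def}
Let $b>1$. A smooth function $f$ is \emph{of class $\LL^b$} if on each compact set $|\partial^\alpha f|\le\exp(Cb^{|\alpha|})$ for all $\alpha$, with $C$ independent of $\alpha$. A submanifold is of class $\LL^b$ if near each of its points it is, in suitable affine coordinates, the graph $x=\gamma(t)$ of a map of class $\LL^b$.
\end{Def}

The class $\LL^b$ is an algebra and is closed under differentiation.

\begin{Ex}\label{ex}
Every regular sequence is bounded by $e^{Ck^2}$. Hence every regular Denjoy-Carleman class, and in particular every Gevrey class, is contained in $\LL^b$ for all $b>1$. The implicit function theorem holds in regular classes \cite[section 2]{Fu}, so their submanifolds are of class $\LL^b$.
\end{Ex}

If $S$ is a smooth submanifold and $\WF u\cap N^*S=\emptyset$, then the restrictions $\partial^\alpha u|_S\in\D'(S)$ are well defined \cite[Theorem 8.2.4]{Ho}. We say that $u$ is \emph{flat on $S$} if they all vanish.

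The hypothesis on $\WF_\M u$ will be used through the following decomposition.

\begin{Lem}\label{wedge}
Let $u$ be a distribution near $0\in\R^N$ such that $\WF_\M u$ contains no covector $(0,\xi)$ over the origin. Then on some ball $U$ about the origin
\begin{equation}\label{dec}
u=u_0+\sum_{j=1}^Jb(F_j),\qquad u_0\in\E_\M(U).
\end{equation}
Here $b(F_j)$ is the boundary value of a function $F_j$ holomorphic in $\{X+iY: X\in U,\ Y\in V_j,\ |Y|<r\}$, with $|F_j|\le C|Y|^{-s}$ for some $s\in\N$. Each $V_j$ is an open convex cone containing a unit vector $(y_j,0)$.
\end{Lem}
\begin{proof}
Near the origin $\WF_\M u$ lies in a cone $|\xi|\le A|\tau|$. Cover $\R^N\setminus\{0\}$ by finitely many narrow closed cones $G_j$. By \cite[Corollary 8.4.13]{Ho}, applied to a cutoff of $u$, we have $u=\sum u_j$ near the origin, where $\WF_\M u_j$ is the part of $\WF_\M u$ with directions in $G_j$ or a subset of it. If $G_j$ misses the cone $|\xi|\le A|\tau|$, then $u_j\in\E_\M$. Otherwise, $G_j$ being narrow, there is a unit vector $y_j$ with $y_j\cdot\tau>0$ on $G_j$. So $G_j$ lies in the dual cone of a convex conic neighbourhood of $(y_j,0)$. By \cite[Theorem 8.4.15]{Ho}, $u_j$ then differs by an element of $\E_\M$ from a boundary value of the required form.
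\end{proof}

\section{Restriction of distributions to graphs}\label{sec:graphs}
In this section $S$ is a smooth submanifold with $m=\dim S\ge1$ and $d\ge1$, and $u$ is a distribution with $\WF_\M u\cap N^*S=\emptyset$ that is flat on $S$. We work near one point of $S$. After an affine change of coordinates this point is the origin and $S$ is given by $x=\gamma(t)$, where $\gamma(0)=0$ and $\gamma'(0)=0$.

Apply Lemma \ref{wedge} and fix $c_0\in(0,1/4)$ such that each $V_j$ contains the closed ball of radius $3c_0$ about $(y_j,0)$. A dilation replaces $\gamma$ by $\delta^{-1}\gamma(\delta\,\cdot)$ and leaves the cones unchanged. So we may assume that $U$ has radius $4$ and that $r=4$. Let $\B$ be the open unit ball of $\R^m$. We multiply $\gamma$ by a fixed Gevrey test function equal to $1$ near $\overline\B$ and set
\[
G_k=\int(1+|\tau|)^k|\hat\gamma(\tau)|\,d\tau .
\]
By the choice of the dilation we can make $G_1$ as small as we wish. If $S$ is of class $\LL^e$, then $G_k\le\exp(Ce^k)$.

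Let $\eta\colon\overline\B\to\R^d$ be smooth with $|\eta|,|\eta'|\le c_0$. The tangent vectors $(y_j,\eta'y_j)$ of its graph lie in $V_j$, and the directions of $\WF u$ lie in the union of the dual cones $V_j^\circ$. Therefore $u$ and its derivatives can be restricted to the graph. If $v$ is a cutoff of $u$ and $g$ is a test function supported in $\overline\B$, then
\begin{equation}\label{trace}
\langle u(\cdot,\eta(\cdot)),g\rangle=(2\pi)^{-N}\iint\hat v(\tau,\xi)\Bigl(\int e^{i(\tau\cdot t+\xi\cdot\eta(t))}g(t)\,dt\Bigr)d\tau\,d\xi .
\end{equation}
The inner integral decreases rapidly in a conic neighbourhood of $\bigcup V_j^\circ$, uniformly for $\eta$ and $g$ in bounded subsets of $C^\infty$, and $\hat v$ decreases rapidly outside it. Hence \eqref{trace} is continuous in $(\eta,g)$ for the $C^\infty$ topology and can be differentiated with respect to parameters by the chain rule.

Put $\rho(t)=1-t\cdot t$ and, for $\lambda\ge1$,
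\[
\Omega_\lambda=\Bigl\{t+iy:\ t\in\B,\ |y|<\frac{\rho(t)}{100\lambda}\Bigr\}.
\]
These sets decrease as $\lambda$ grows, and on $\Omega_1$ we have $|\rho(t+iy)-\rho(t)|\le\rho(t)/40$.

\begin{Def}
A smooth map $\eta\colon\overline\B\to\R^d$ is \emph{$\lambda$-admissible} if it extends holomorphically to $\Omega_\lambda$ with $|\eta|,|\eta'|\le c_0$. We denote by $H_\lambda$ the set of smooth maps $h\colon\overline\B\to\R^d$ that extend holomorphically to $\Omega_\lambda$ with $|h(t)|\le\rho(\real t)$.
\end{Def}

Fix a function $\psi$ equal to $e^{-1/\rho}$ times a polynomial on $\B$, and to zero elsewhere. We regard $\partial_x^nu$ as a symmetric $n$-linear form on $\R^d$ and define
\[
T_n(\eta;h_1,\dots,h_n)=\bigl\langle(\partial_x^nu)(\cdot,\eta(\cdot)),\ \psi\,h_1\otimes\dots\otimes h_n\bigr\rangle .
\]

\begin{Prop}\label{apriori}
There is a constant $C$ such that for all $n\ge0$, $\lambda\ge1$, all $\lambda$-admissible $\eta$ and all $h_1,\dots,h_n\in H_\lambda$
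\[
|T_n(\eta;h_1,\dots,h_n)|\le C^{n+1}\bigl(M_n+n!\,\lambda^{n+s}\bigr).
\]
\end{Prop}
\begin{proof}
The term $u_0$ in \eqref{dec} contributes at most $C^{n+1}M_n$. Consider a term $b(F)$ with vector $y$ and cone $V$. The smooth functions $F(t+i\eps y,x)$ converge to $b(F)$ in $\D'_{V^\circ}$ as $\eps\to0$, because the estimates in the proof of \cite[Theorem 8.1.6]{Ho} are uniform in $\eps$. Their restrictions to the graph therefore converge, and it suffices to bound
\[
\int_\B\psi(t)\,(\partial_x^nF)(t+i\eps y,\eta(t))[h_1(t),\dots,h_n(t)]\,dt
\]
uniformly for small $\eps>0$.

We deform $\B$ through the chains $t\mapsto t+i\sigma\rho(t)y$, $0\le\sigma\le\sigma_0=1/(200\lambda)$. They lie in $\Omega_\lambda$ and have the same boundary. On them $|\imag\eta|\le c_0\sigma\rho(t)$. Thus the argument of $F$ stays in the wedge, even if we move its $x$-component by a complex vector of length $c_0(\sigma\rho(t)+\eps)$. The integrand is holomorphic and, for fixed $\eps$, bounded during the deformation. By Stokes' theorem we may integrate over the chain $\sigma=\sigma_0$. There Cauchy's inequalities bound the integrand by
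\[
Ce^{-1/(2\rho)}\cdot C^nn!\,(\lambda/\rho)^{n+s}\cdot\rho^n\le C^{n+1}n!\,\lambda^{n+s}.\qedhere
\]
\end{proof}

Next we connect $\gamma$ to an open family of analytic graphs.

\begin{Lem}\label{path}
Let $G_1$ be sufficiently small. For each $z\in\R^d$ with $|z|\le c_0/10$ there is a $C^1$ path $\ell\mapsto\eta_\ell\in C^\infty(\overline\B,\R^d)$, $\ell\ge0$, with the following properties.
\begin{enumerate}
\item $\eta_\ell$ is $e^\ell$-admissible, even with $c_0/2$ in place of $c_0$, and $\eta_\ell\to\gamma$ in $C^\infty(\overline\B)$ as $\ell\to\infty$.
\item $\eta_0=\Gamma_0+\rho z$, where $\Gamma_0$ is independent of $z$ and $|\Gamma_0|\le c_0/20$.
\item $\partial_\ell\eta_\ell=w(\ell)h_\ell$, where $h_\ell\in H_{e^\ell}$ and $w(\ell)=C\inf_{k\ge1}(k+1)!\,(1+G_k)e^{-k\ell}$.
\end{enumerate}
\end{Lem}
\begin{proof}
For $\real a>0$ let $\vartheta(a)=c\,e^{-a-1/a}$, with $c$ chosen such that $\int_\R\vartheta(e^{2\sigma})\,d\sigma=1$, and let $\Theta(a)=\int_0^\infty\vartheta(ae^{2\sigma})\,d\sigma$. Then $2a\Theta'(a)=-\vartheta(a)$. With $\lambda=e^\ell$ and $a=\rho(t)^2|\tau|^2/\lambda^2$ we define
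\[
\Gamma_\ell(t)=(2\pi)^{-m}\int e^{it\cdot\tau}\hat\gamma(\tau)\Theta(a)\,d\tau,\qquad\text{so that}\qquad
\partial_\ell\Gamma_\ell(t)=(2\pi)^{-m}\int e^{it\cdot\tau}\hat\gamma(\tau)\vartheta(a)\,d\tau .
\]
On $\B$ these functions are real-valued and $\gamma=\Gamma_\ell+\int_\ell^\infty\partial_\sigma\Gamma_\sigma\,d\sigma$.

Let $t\in\Omega_\lambda$ and put $R=\rho(\real t)|\tau|/\lambda$. Then $|e^{it\cdot\tau}|\le e^{R/100}$, while $a/R^2$ is within $1/10$ of $1$. Consequently
\[
|e^{it\cdot\tau}\Theta(a)|\le C,\qquad |e^{it\cdot\tau}\vartheta(a)|\le Ce^{-1/R}\le Ck!\,R^k\quad(k\ge0).
\]
So $\Gamma_\ell$ is holomorphic in $\Omega_\lambda$, and there
\begin{equation}\label{Gdot}
|\Gamma_\ell|+|\Gamma_\ell'|\le CG_1,\qquad|\partial_\ell\Gamma_\ell|\le Ck!\,G_k\bigl(\rho(\real t)/\lambda\bigr)^k .
\end{equation}
For the bound on $\Gamma_\ell'$ we used $\nabla_t\Theta(a)=-\vartheta(a)\nabla\rho/\rho$ and the estimate for $\vartheta$ with $k=1$. By Cauchy's inequalities every derivative of $\partial_\ell\Gamma_\ell$ is $O((\rho/\lambda)^k)$ on $\B$, for every $k$. Hence $\ell\mapsto\Gamma_\ell$ is a $C^1$ path in $C^\infty(\overline\B)$ converging to $\gamma$.

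Now take $\eta_\ell=\Gamma_\ell+e^{1-\lambda}\rho z$. The three properties follow from \eqref{Gdot} and $\lambda e^{-\lambda}\le(k+1)!\,\lambda^{-k}$.
\end{proof}

The function $w$ is positive and continuous, since locally only finitely many $k$ compete in the infimum. It is $O(e^{-Q\ell})$ for every $Q$. If $S$ is of class $\LL^e$, then the choice $k=\lfloor\log\ell\rfloor$ for large $\ell$ gives
\begin{equation}\label{wcrit}
w(\ell)\le C\exp(-\ell\log\ell+C\ell),\qquad\ell\ge0 .
\end{equation}

For fixed $z$ and $\psi$ we introduce the continuous functions
\begin{equation}\label{gn}
g_n(\ell)=\max\bigl\{|T_n(\eta_\ell;h_{\ell_1},\dots,h_{\ell_n})|:\ 0\le\ell_1,\dots,\ell_n\le\ell\bigr\},
\end{equation}
and we adopt the convention $g_n(\infty)=0$.

\begin{Prop}\label{system}
For all $n\ge0$ we have
\begin{align}
g_n(\ell)&\le g_n(\ell')+\int_\ell^{\ell'}g_{n+1}(\sigma)w(\sigma)\,d\sigma,&&0\le\ell<\ell'\le\infty,\label{A}\\
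g_n(\ell)&\le C^{n+1}\bigl(M_n+n!\,e^{(n+s)\ell}\bigr),&&0\le\ell<\infty.\label{Bd}
\end{align}
\end{Prop}
\begin{proof}
The sets $H_\lambda$ increase with $\lambda$, so \eqref{Bd} follows from Proposition \ref{apriori}. Fix $\ell_1,\dots,\ell_n\le\ell$ and write $h=(h_{\ell_1},\dots,h_{\ell_n})$. By the chain rule $\partial_\sigma T_n(\eta_\sigma;h)=w(\sigma)T_{n+1}(\eta_\sigma;h,h_\sigma)$. Moreover $T_n(\eta_\sigma;h)\to T_n(\gamma;h)=0$ as $\sigma\to\infty$, because $u$ is flat on $S$. Integration from $\ell$ to $\ell'$ gives \eqref{A}.
\end{proof}

\section{A variant of the Denjoy-Carleman Theorem}\label{sec:DC}
The inequalities \eqref{A} resemble those satisfied by the derivatives of a function that is flat at $\ell=\infty$. However, the bounds \eqref{Bd} degenerate at that very point. The next theorem shows when the degeneration is harmless.

\begin{Thm}\label{DC}
Let $w$ be positive and continuous on $[0,\infty)$ with $w(\ell)=O(e^{-Q\ell})$ for every $Q$. Let $g_n\ge0$ be continuous functions satisfying \eqref{A} and \eqref{Bd}. Then $g_0\equiv0$ provided that either \eqref{wcrit} holds, or there are $C$ and $q\ge1$ such that
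\begin{equation}\label{poly}
\sup_\ell g_n(\ell)\le\exp(Cn^q),\qquad n\ge1 .
\end{equation}
\end{Thm}

We write $A_n=\sup g_n$ and $W(\ell)=\int_\ell^\infty w$. Note that $A_n$ is finite, by \eqref{A} with $\ell'=\infty$ and \eqref{Bd}. The proof requires two lemmas.

\begin{Lem}\label{lem1}
Condition \eqref{wcrit} implies \eqref{poly} with $q=2$.
\end{Lem}
\begin{proof}
We shift the index and write $\tilde g_p=g_{p-s}$ and $\tilde A_p=A_{p-s}$. By \eqref{M}, \eqref{wcrit} and \eqref{Bd} there is $D\ge1$ with
\[
\tilde g_p(\ell)\le e^{p\ell+Dp^2},\qquad w(\ell)\le Ce^{-\omega(\ell)},\qquad\text{where }\omega(\ell)=\ell\log\ell-D\ell .
\]
From \eqref{A} we have $\tilde A_{p-1}\le\int_0^\infty\tilde g_pw$. The maximum of $(p+1)\ell-\omega(\ell)$ equals $e^{p+D}$, so a first consequence is $\log\tilde A_p\le Ce^p$. Define
\[
x_p=\max\bigl\{p,\ p^{-1}\log\tilde A_p-Dp\bigr\}.
\]
Then $p\le x_p\le Ce^p/p$ and $\tilde g_p(\ell)\le\exp(p\min\{\ell,x_p\}+Dp^2)$. It suffices to show that $x_p=p$ for all large $p$.

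For large $p$ the function $p\min\{\ell,x_p\}-\omega(\ell)$ has derivative at least $1$ on $(0,x_p)$ and at most $-1$ on $(x_p,\infty)$. Therefore
\[
\log\tilde A_{p-1}\le px_p-\omega(x_p)+Dp^2+C .
\]
Suppose that $x_{p-1}>p-1$ for some large $p$. Then the left-hand side equals $(p-1)x_{p-1}+D(p-1)^2$. Using $x_p\ge p$ we obtain
\begin{equation}\label{rec}
(p-1)x_{p-1}\le x_p\,(p-1-L_p),\qquad L_p=\log x_p-3D-2 .
\end{equation}
As $p$ is large, $L_{p-1},L_p\ge1$. Now \eqref{rec} shows that $x_p>p$, so by induction \eqref{rec} holds for all subsequent indices.

Put $\theta_p=L_p/p$. By \eqref{rec} we have $0<\theta_p<1$ and
\[
L_p-L_{p-1}\ge-\log(1-\theta_p)\ge\theta_p+\tfrac12\theta_p^2,\qquad\text{that is,}\qquad\theta_p-\theta_{p-1}\ge\frac{\theta_p^2}{2(p-1)} .
\]
Thus $\theta_p$ increases, with increments at least $c/p$. This contradicts $\theta_p<1$.
\end{proof}

\begin{Lem}\label{lem2}
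Condition \eqref{poly} implies that $A_n\le C^{n+1}M_n$ for all $n$.
\end{Lem}
\begin{proof}
Iterating \eqref{A} with $\ell'=\infty$ gives $g_n(\ell)\le A_{2n}W(\ell)^n/n!$. Let $n\ge s$ and $x\ge0$. We use this estimate for $\ell\ge x$ and \eqref{Bd} for $\ell\le x$, and find
\[
A_n\le C^{n+1}\bigl(M_n+n!\,e^{2nx}\bigr)+A_{2n}W(x)^n/n! .
\]
Set $\alpha_n=\max\{1,(A_n/M_n)^{1/n}\}$ and $\mu_n=(M_n/n!)^{1/n}\ge1$. Since $M_{2n}\le C^nM_n^2$, it follows for every $Q$ that
\[
\alpha_n\le C_Q\bigl(1+e^{2x}/\mu_n+\alpha_{2n}^2\,\mu_n\,e^{-Qx}\bigr).
\]
Take $\kappa=2^{-q}$, $Q=4/\kappa$ and $e^{2x}=\mu_n\alpha_{2n}^\kappa$. The result is $\alpha_n\le C\alpha_{2n}^\kappa$, whence $\log\alpha_n\le C+\kappa^j\log\alpha_{2^jn}$ for all $j$, with $C$ independent of $n$ and $j$. By \eqref{poly} the last term tends to $0$ as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DC}]
By the two lemmas $g_n\le R_n:=C^{n+1}M_n$. We conclude with the argument that Bang \cite{Ba} and Cohen \cite{Co} used for the Denjoy-Carleman theorem. The quotients $\nu_k=R_k/R_{k-1}$ increase and $\sum1/\nu_k=\infty$. Consider the statement
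\[
\mathrm S(k,r):\qquad g_n(\ell)\le2^{n-k}R_n\quad\text{for all }n\ge0\text{ and all }\ell\in[0,\infty]\text{ with }W(\ell)\le r .
\]
By our convention $\mathrm S(k,0)$ is true for all $k$.

We claim that $\mathrm S(k,r)$ implies $\mathrm S(k-1,r+1/(4\nu_k))$. The required bound is trivial for $n\ge k-1$, and we proceed by descending induction on $n$. If $r<W(\ell)\le r+1/(4\nu_k)$, choose $\ell'$ with $W(\ell')=r$. Then \eqref{A} gives for $n\le k-2$
\[
g_n(\ell)\le2^{n-k}R_n+\frac{2^{n-k+2}R_{n+1}}{4\nu_k}\le2^{n-k+1}R_n,
\]
which proves the claim. Since $\sum1/\nu_k$ diverges, $\mathrm S(k,r)$ holds for all $k$ and $r$. Letting $k\to\infty$ we obtain $g_0\equiv0$.
\end{proof}

\section{Flat functions with spectrum in a cone}\label{sec:flat}
In this section $m=d=1$, and $\|\cdot\|$ is the supremum norm over real arguments. We show that the threshold in Lemma \ref{lem1} comes from an actual example. It rests on the identity
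\[
-\frac{2\cos\varphi}{(n+1)\eps}\,(z-\eps\cos\varphi)^{n+1}=z^n+\text{oscillating terms}+\text{terms of lower degree in }z .
\]
After a correction of the first factor the terms of lower degree oscillate as well. With $\varphi=\lambda t$, a zero of order $n$ on a curve becomes a zero of order $n+1$ on a perturbed curve. The oscillating terms have size $\eps^{-1}\lambda^{-n-1}$ at the distance $|z|=1/\lambda$, and the condition on the spectrum allows us to keep them of this size everywhere.

\begin{Thm}\label{flat}
Let $b>e$ and $0<\delta<1$. There are a real periodic function $\gamma$ of class $\LL^b$ with $|\gamma|,|\gamma'|\le\delta$ and a smooth function
\[
f(t,x)=\sum_{(\tau,\xi)\in\Z^2,\ |\xi|\le\delta|\tau|}c_{\tau\xi}\,e^{i(\tau t+\xi x)}
\]
that is flat on the curve $x=\gamma(t)$ and has the following two properties.
\begin{enumerate}
\item There is $\tau_0>0$ such that $c_{\tau_0\xi}\ne0$ for some $\xi$, while $c_{-\tau_0,\xi}=0$ for all $\xi$.
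\item There is a sequence $\Lambda_n\to\infty$ such that $c_{\tau\xi}=0$ whenever $\Lambda_n<|\tau|<2\Lambda_n$.
\end{enumerate}
\end{Thm}
\begin{proof}
Since $B^{B/(B-1)}\to e$ as $B\to1$, we can choose $B>1$ and $0<\theta<\theta'<1$ with
\[
B^{1/\theta}\le b,\qquad\theta<\theta'(1-1/B).
\]
We set
\[
\lambda_n=\lceil\exp B^n\rceil,\qquad\Lambda_n=2n^2\lambda_n,\qquad\eps_n=\exp(-\theta nB^n),\qquad A_n=\exp(\theta'nB^n).
\]
The choice of $\theta$ ensures that
\begin{equation}\label{room}
A_{n+1}\ge\exp(cnB^n)\,A_n/\eps_{n+1}.
\end{equation}
For a large integer $n_0$ let
\[
\gamma_n(t)=\sum_{n_0<j\le n}\eps_j\cos\lambda_jt,\qquad\gamma=\lim_{n\to\infty}\gamma_n .
\]
Then $\|\gamma^{(k)}\|\le2^k\sum_j\exp((k-\theta j)B^j)$. For $j\le k/\theta$ the exponent is at most $CB^{k/\theta}$, and the remaining terms have a bounded sum. So $\gamma$ is of class $\LL^b$. If $n_0$ is large, then $|\gamma_n|,|\gamma_n'|\le\delta$ in the strip $|\imag t|\le1/\Lambda_n$.

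We shall construct trigonometric polynomials $f_n$, $n\ge n_0$, with spectrum in $|\xi|\le\delta|\tau|\le\delta\Lambda_n$ such that
\begin{equation}\label{ind}
\|f_n\|\le2,\qquad\|\partial_x^nf_n\|\le A_n,\qquad|\partial_x^jf_n(t,\gamma_n(t))|\le\eps_{n+1}^n\quad(j<n,\ t\in\R).
\end{equation}
Moreover $v=f_{n+1}-f_n$ will have its spectrum in $|\tau|\ge\lambda_{n+1}/2$ and will satisfy
\begin{equation}\label{vsize}
\|v\|\le\tfrac12A_{n+1}\lambda_{n+1}^{-n-1}\le\exp\bigl(-(1-\theta')(n+1)B^{n+1}\bigr).
\end{equation}
We start with $f_{n_0}=e^{i\lambda_{n_0}t}\sin^{n_0}x$.

Suppose that $f_n$ has been found. We abbreviate $\lambda=\lambda_{n+1}$, $\eps=\eps_{n+1}$, $\Lambda=\Lambda_n$, and put
\[
K=n^2,\qquad\sigma=A_n\eps^{-1}\lambda^{-n-1}.
\]
The letter $E$ stands for factors bounded by $\exp(n^C)$, where $C$ depends neither on $n$ nor on $n_0$. As $n\ge n_0$ is large, we have $2\Lambda\le\lambda/2$, $4\eps\lambda\le1$ and $\sigma\le1$.

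\emph{The oscillating Taylor polynomial.} Let $a_j(t)=\partial_x^jf_n(t,\gamma_n(t))/j!$ for $0\le j\le K$. By \eqref{ind} and Bernstein's inequality
\begin{equation}\label{aj}
\|a_j\|\le A_n\eps^{n-j}\quad(j\le n),\qquad\|a_j\|\le A_n\Lambda^{j-n}\quad(j\ge n).
\end{equation}
Let $t_{lk}$ be the coefficient of $y^k$ in the Chebyshev polynomial of degree $l$, so that $|t_{lk}|\le3^l$. Put $\beta_k(\varphi)=t_{0k}+2\sum_{l=1}^Kt_{lk}\cos l\varphi$. If $p$ is a polynomial of degree at most $K$, then the mean value of $\beta_k(\varphi)p(\cos\varphi)$ is the coefficient of $y^k$ in $p(y)$, as one checks on the Chebyshev polynomials. With $d_j=\max\{j,n+1\}$ it follows that
\[
p_j(\varphi,z)=\binom{d_j}{j}^{-1}(-\eps)^{j-d_j}\,\beta_{d_j-j}(\varphi)\,(z-\eps\cos\varphi)^{d_j}-z^j
\]
has mean value zero in $\varphi$. It has degree at most $2K$ in $\varphi$ and at most $d_j$ in $z$, and its coefficient of $z^r$ is bounded by $E\eps^{j-r}$. Write
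\[
\sum_{j=0}^Ka_j(t)p_j(\varphi,z)=\sum_{r=0}^Kb_r(t,\varphi)z^r .
\]
From \eqref{aj}, $\eps\lambda\le1$ and $\Lambda\le\lambda$ we obtain
\begin{equation}\label{br}
\|b_r\|\lambda^{-r}\le E\sum_{j=0}^K\|a_j\|\,\eps^j(\eps\lambda)^{-d_j}\le E\sigma .
\end{equation}

\emph{Extension in $x$.} Let $\kappa=\lfloor\delta\lambda/(4K)\rfloor$. Let $q_r(z)$ be the Taylor polynomial of degree $K$ of $(\log(1+\zeta)/i\kappa)^r$ at $\zeta=0$, evaluated at $\zeta=e^{i\kappa z}-1$. Then $q_r(z)=z^r+O(z^{K+1})$. The Taylor coefficient of order $l$ of $(\log(1+\zeta))^r$ is at most $2^l$ in modulus, so $|q_r(z)|\le8^{K+1}\kappa^{-r}\le E\lambda^{-r}$ for $|\imag z|\le1/\kappa$. We define
\[
\tilde v(t,x)=\sum_{r=0}^Kb_r(t,\lambda t)\,q_r\bigl(x-\gamma_n(t)\bigr).
\]
By \eqref{br} we have $\|\tilde v\|\le E\sigma$. For real $t$,
\[
(f_n+\tilde v)(t,\gamma_n(t)+z)=\sum_{j=0}^Ka_j(t)\bigl(z^j+p_j(\lambda t,z)\bigr)+R(t,z),
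\]
where $R$ is entire in $z$, vanishes to order $K+1$ at $z=0$, and is bounded by $E$ for $|z|\le1/\lambda$. The sum on the right is divisible by $(z-\eps\cos\lambda t)^{n+1}$. The Schwarz lemma and Cauchy's inequalities, applied to $R$, therefore give
\begin{equation}\label{err1}
\bigl|\partial_x^j(f_n+\tilde v)(t,\gamma_{n+1}(t))\bigr|\le E\eps^{-n}(2\eps\lambda)^{K+1}\le\exp(-\theta n^3B^n),\qquad j\le n .
\end{equation}

\emph{Truncation of the spectrum.} Since the $p_j$ have mean value zero,
\[
\tilde v(t,x)=\sum_{1\le|k|\le2K}\ \sum_{l=0}^Kg_{kl}(t)\,e^{i(k\lambda t+l\kappa x)} .
\]
Here $g_{kl}$ is the product of $e^{-il\kappa\gamma_n(t)}$ and a linear combination of the $a_j(t)$ with coefficients bounded by $E\eps^{-K}$. In the strip $|\imag t|\le1/\Lambda$ we have $|\imag\gamma_n|\le1/\Lambda$. Hence $|a_j|\le2e^2\Lambda^K$ and $|e^{-il\kappa\gamma_n}|\le e^{\lambda/(4\Lambda)}$ there, and the Fourier coefficients of $g_{kl}$ satisfy
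\[
|\hat g_{kl}(\nu)|\le E(\Lambda/\eps)^K\exp\bigl((\lambda/4-|\nu|)/\Lambda\bigr).
\]
We obtain $v$ from $\tilde v$ by deleting the frequencies $|\nu|>\lambda/2$ from each $g_{kl}$. The spectrum of $v$ lies in the set $\lambda/2\le|\tau|\le\Lambda_{n+1}$, $0\le\xi\le\delta\lambda/4$. Because $\lambda/\Lambda\ge\exp(cB^n)$, we have
\begin{equation}\label{err2}
\|\partial_x^j(v-\tilde v)\|\le E(\lambda/\eps)^{3K}e^{-\lambda/(4\Lambda)}\le\exp(-n^3B^n),\qquad j\le n .
\end{equation}
In particular $\|v\|\le E\sigma$, and \eqref{vsize} follows from \eqref{room}.

Let $f_{n+1}=f_n+v$. Summing the bounds \eqref{vsize} gives $\|f_{n+1}\|\le2$. By Bernstein's inequality $\|\partial_x^{n+1}f_{n+1}\|\le\Lambda A_n+\lambda^{n+1}\|v\|\le A_{n+1}$. The last part of \eqref{ind} follows from \eqref{err1} and \eqref{err2}, since $\log(1/\eps_{n+2}^{n+1})=O(n^2B^n)$. This completes the induction.

By \eqref{vsize} and Bernstein's inequality, $f_n$ converges in $C^\infty$ to a function $f$. By \eqref{ind} all derivatives $\partial_x^jf$ vanish on the graph of $\gamma$, so $f$ is flat there. Property (1) holds with $\tau_0=\lambda_{n_0}$, and property (2) holds because $2\Lambda_n\le\lambda_{n+1}/2$.
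\end{proof}

\begin{Rem}\label{gap}
We recall Beurling's gap theorem, see Koosis \cite[chapter VII.A]{Ko}. Suppose that a finite complex measure on $\R$ has no mass in an increasing sequence of disjoint intervals $(a_n,b_n)\subset(0,\infty)$ with $\sum(b_n/a_n-1)^2=\infty$. If its Fourier transform vanishes on an interval, then the measure is zero. By (2), the function $f(\cdot,x)$ can therefore vanish on an interval only if it vanishes identically. By (1) this is excluded for a dense set of $x$. Hence $\supp f=\R^2$.
\end{Rem}

\section{Uniqueness and Non-uniqueness Theorems}\label{sec:uniq}
We begin with the extension of Boman's theorem.

\begin{Thm}\label{boman}
Let $S$ be a submanifold of class $\LL^e$ and let $u$ be a distribution near $S$ with $\WF_\M u\cap N^*S=\emptyset$. If $u$ is flat on $S$, then $u=0$ in a neighbourhood of $S$.
\end{Thm}
\begin{proof}
If $S$ is open there is nothing to prove. If $S$ is a point, then $u\in\E_\M$ near it and the Denjoy-Carleman theorem applies. Otherwise we are in the situation of section \ref{sec:graphs}, and \eqref{wcrit} holds. Proposition \ref{system} and Theorem \ref{DC} give $g_0(0)=0$, that is,
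\[
\bigl\langle u(\cdot,\Gamma_0+\rho z),\psi\bigr\rangle=0
\]
for $|z|\le c_0/10$ and all $\psi$ of the form $e^{-1/\rho}$ times a polynomial. A distribution of compact support that annihilates all polynomials is zero. So the restriction of $u$ to each of these graphs vanishes over $\B$.

The map $(t,z)\mapsto(t,\Gamma_0(t)+\rho(t)z)$ is a diffeomorphism of $\B\times\{|z|<c_0/10\}$ onto an open set, which contains the origin because $|\Gamma_0(0)|\le c_0/20$. By \eqref{trace} the pull-back of $u$ is a smooth function of $z$ with values in $\D'(\B)$, and all its values are zero. Thus $u=0$ near the origin.
\end{proof}

If $S$ is only smooth, a slightly stronger form of flatness is enough.

\begin{Thm}\label{decay}
Let $S$ be a smooth submanifold and let $u$ be a continuous function near $S$ with $\WF_\M u\cap N^*S=\emptyset$. If for some $\delta>0$
\[
|u|\le C\exp\bigl(-|\log\dist(\cdot,S)|^{1+\delta}\bigr)
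\]
near $S$, then $u=0$ in a neighbourhood of $S$.
\end{Thm}
\begin{proof}
We use the notation of section \ref{sec:graphs}. Since $u$ is continuous, its restrictions to graphs are the pointwise ones. The smooth $\D'$-valued function $z\mapsto u(\cdot,\gamma+z)$ vanishes to infinite order at $z=0$, so $u$ is flat on $S$. In view of the previous proof it remains to verify \eqref{poly} for the functions \eqref{gn}.

Let $\lambda=e^\ell$, let $h_1,\dots,h_n\in H_\lambda$ and put $r=c\,n^{-1}\lambda^{-n-1-s}$ with a small constant $c$. By Cauchy's inequalities $|h_j'|\le C\lambda$ on $\Omega_{2\lambda}$. Hence the maps $\eta=\eta_\ell+\sum\sigma_jh_j$, $0\le\sigma_j\le r$, are $2\lambda$-admissible. They satisfy $|\eta-\gamma|\le C/\lambda$, so $|T_0(\eta)|\le C\exp(-c\ell^{1+\delta})$.

The integral of $T_n(\eta;h_1,\dots,h_n)$ over the cube $[0,r]^n$ is an alternating sum of $2^n$ values of $T_0$. By Proposition \ref{apriori} the integrand differs from its value at $\sigma=0$ by at most
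\[
nr\,C^{n+2}\bigl(M_{n+1}+(n+1)!\,\lambda^{n+1+s}\bigr)\le C^{n+2}M_{n+1}.
\]
Therefore
\[
g_n(\ell)\le C(2/r)^n\exp(-c\ell^{1+\delta})+C^{n+2}M_{n+1}\le\exp\bigl(Cn^2(\ell+1)-c\ell^{1+\delta}\bigr)+e^{Cn^2}.
\]
Maximizing over $\ell$ gives \eqref{poly} with $q=2+2/\delta$.
\end{proof}

Let $P$ be a differential operator with coefficients in $\E_\M$, or a square system of such operators. We call $S$ \emph{non-characteristic} if $N^*S\cap\Char P=\emptyset$. The microlocal elliptic regularity theorem states that $\WF_\M u\subseteq\WF_\M Pu\cup\Char P$. It is \cite[Theorem 8.6.1]{Ho} for analytic coefficients and \cite[Theorem 6.1]{Fu} for regular sequences of moderate growth and for systems. We obtain Holmgren's theorem in arbitrary codimension.

\begin{Cor}\label{holmgren}
Let $P$ have coefficients in $\E_\M$, let $S$ be a smooth non-characteristic submanifold, and let $u$ be a distribution solution of $Pu=0$ that is flat on $S$. Then $u=0$ near $S$ in each of the following cases:
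\begin{enumerate}
\item $S$ is of class $\LL^e$, for instance of some Gevrey class;
\item $u$ belongs to some regular Denjoy-Carleman class, for instance to a Gevrey class.
\end{enumerate}
\end{Cor}
\begin{proof}
The first case follows from Theorem \ref{boman} and Example \ref{ex}. In the second case Taylor's formula gives locally $|u|\le Ce^{Ck^2}\dist(\cdot,S)^k$ for all $k$. Thus $|u|\le C\exp(-c|\log\dist(\cdot,S)|^2)$, and Theorem \ref{decay} applies.
\end{proof}

We turn to non-uniqueness. The function $f$ of Theorem \ref{flat} has its analytic wavefront set in the cone $|\xi|\le\delta|\tau|$, as the sum of the boundary values of two functions holomorphic in the tubes $\pm\imag t>\delta|\imag x|$. So Boman's theorem already fails for a smooth curve in the plane. To obtain a solution of a differential equation we use $f$ as Cauchy datum on a timelike plane.

\begin{Thm}\label{wave}
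For every $b>e$ there are a timelike curve $S=\{(t,\gamma(t),0):t\in\R\}$ of class $\LL^b$ and a real function $u\in C^\infty(\R^3)$, bounded together with each of its derivatives, such that
\[
\partial_t^2u-\partial_x^2u-\partial_y^2u=0,\qquad u\text{ is flat on }S,\qquad\supp u=\R^3 .
\]
\end{Thm}
\begin{proof}
Take $\gamma$ and $f$ from Theorem \ref{flat} with $\delta=1/2$ and put
\[
u(t,x,y)=\real\sum c_{\tau\xi}\,e^{i(\tau t+\xi x)}\cos\bigl(y\sqrt{\tau^2-\xi^2}\bigr).
\]
The square roots are real and the coefficients decrease rapidly. So $u$ is a smooth solution with bounded derivatives. On $y=0$ we have $\partial_y^{2j}u=(\partial_t^2-\partial_x^2)^j\real f$ and $\partial_y^{2j+1}u=0$, hence $u$ is flat on $S$. By property (1), the Fourier coefficient of $u(\cdot,x,y)$ at $\tau_0$ is a nonzero analytic function of $(x,y)$. The argument of Remark \ref{gap} now gives $\supp u=\R^3$.
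\end{proof}

Adding variables on which $u$ does not depend gives examples in every higher dimension. Constant coefficients are not essential either.

\begin{Thm}\label{hyp}
Let $P$ be a scalar operator of order $\mu\ge1$ with analytic coefficients near the origin of $\R^N$, $N\ge3$, with coordinates $(t,x,y,z)$. Suppose that $P$ is strictly hyperbolic with respect to $dt$ and that the $t$-axis is non-characteristic. Let $b>e$. Then near the origin there are a non-characteristic submanifold $S=\{x=\gamma(t),\ y=0\}$ of class $\LL^b$ and a smooth solution of $Pu=0$ that is flat on $S$ and satisfies $S\subseteq\supp u$.
\end{Thm}
\begin{proof}
We may assume that the principal symbol $p$ is real. Since $dy$ is conormal to the $t$-axis, the plane $y=0$ is non-characteristic. The $\mu$ distinct real roots of $p(0;\tau\,dt+dy)=0$ are thus nonzero, so $p(0;dt+\eta\,dy)=0$ also has $\mu$ distinct real roots $\eta$. Regard $\omega$ as an additional variable near $0$. Let $\phi_1,\dots,\phi_\mu$ be the corresponding solutions of the eikonal equation with initial value $t+\omega x$ on $y=0$. They are analytic and real.

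We use the convergence of progressing wave expansions for simple characteristics, see Hamada \cite{Ha}, and also Ludwig \cite{Lu} and Mizohata \cite{Mi}. There are functions $a_{jk}$, holomorphic on a common neighbourhood of the origin and satisfying $|a_{jk}|\le C^{k+1}k!$, with the following property. For any sequence $(F_k)_{k\in\Z}$ of functions with $F_k'=F_{k-1}$, the series
\[
\sum_{j=1}^\mu\sum_{k\ge0}a_{jk}F_k(\phi_j)
\]
formally solves $Pu=0$ with Cauchy data $(F_0(t+\omega x),0,\dots,0)$ on $y=0$.

Take $\omega=\xi/\tau$ and $F_0(\sigma)=e^{i\tau\sigma}$, and for $k>0$ let $F_k$ be the primitive of $F_{k-1}$ that vanishes at $0$. Then $|F_k(\sigma)|\le|\sigma|^k/k!$ for real $\sigma$ and $k\ge0$, and $|F_{-k}|=|\tau|^k$. So for small $\delta$ and $|\xi|\le\delta|\tau|$ the series converges in $C^\infty$ on a fixed real neighbourhood of the origin. Its sum $u_{\tau\xi}$ is an exact solution whose derivatives of order $r$ are bounded by $C_r(1+|\tau|)^r$.

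Let $\gamma$ and $f$ be given by Theorem \ref{flat} and put $u=\sum c_{\tau\xi}u_{\tau\xi}$. This is a smooth solution with Cauchy data $(f,0,\dots,0)$. By the equation, every derivative of $u$ on $y=0$ is a differential operator applied to $f$, so $u$ is flat on $S$. Remark \ref{gap} shows that $S\subseteq\supp u$. Finally $S$ is non-characteristic near the origin for small $\delta$, since it has a tangent vector close to $\partial_t$.
\end{proof}

The solution in Theorem \ref{hyp} is also flat on the timelike curve $S\cap\{z=0\}$. The theorem applies in particular to the wave operator of any analytic Lorentzian manifold of dimension at least three, near any point of an analytic timelike curve.

We summarize our results.

\begin{Cor}\label{main}
For $b>1$ the following statements are equivalent:
\begin{enumerate}
\item $b\le e$.
\item If $S$ is a submanifold of class $\LL^b$, $\WF_\M u\cap N^*S=\emptyset$ and $u$ is flat on $S$, then $u=0$ near $S$.
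\item If $P$ has coefficients in $\E_\M$, then every solution of $Pu=0$ that is flat on a non-characteristic submanifold of class $\LL^b$ vanishes near that submanifold.
\item Every smooth solution of the wave equation on $\R^3$ that is flat on a timelike curve of class $\LL^b$ vanishes near that curve.
\end{enumerate}
In particular (2), (3) and (4) are false for $C^\infty$ submanifolds.
\end{Cor}
\begin{proof}
Theorem \ref{boman} shows that (1) implies (2), and elliptic regularity shows that (2) implies (3). The conormals of a timelike curve are spacelike, so (3) implies (4). By Theorem \ref{wave}, (4) implies (1).
\end{proof}

\end{document}
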